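\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\CW}{\mathcal W}
\newcommand{\CU}{\mathcal U}
\newcommand{\CA}{\mathcal A}
\newcommand{\CT}{\mathcal T}
\newcommand{\CR}{\mathcal R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jt}{\langle t\rangle}

\begin{document}

\title[Global capillary gravity waves]{Global Capillary Gravity Water Waves with Unbounded Sobolev Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

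\begin{abstract}
This paper studies three dimensional irrotational water waves of infinite depth, with gravity and surface tension, near the rest state. For large $s$ we construct solutions which are arbitrarily small in $H^s$ at $t=0$, exist for all $t\ge0$, and whose $H^s$ norm tends to infinity at a polynomial rate. They remain small in $H^{s-1}$ and scatter there. The growth comes from an infinite sequence of cascades, in each of which long gravity waves lift a capillary ripple along a chain of resonant triads.
\end{abstract}

\maketitle

\section{Introduction}

Motivated by the question of what can happen near a water wave that has no unstable spectrum, we construct global solutions of the capillary gravity system which keep transferring energy to higher frequencies for all time.

Consider an irrotational ideal fluid of infinite depth below the graph of $h(t,x)$, $x\in\R^2$. With $\psi$ the trace of the velocity potential and $\CG(h)$ the Dirichlet--Neumann operator, its motion is governed by
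\be\label{E:WW}
h_t=\CG(h)\psi,\qquad
\psi_t=-\frac{|\nabla\psi|^2}2+\frac{(\CG(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}-gh+\sigma\nabla\cdot\frac{\nabla h}{\sqrt{1+|\nabla h|^2}},
\ee
where $g,\sigma>0$. The natural unknown and the dispersion relation are
\[
w=(g-\sigma\Delta)^{\frac12}h+i|D|^{\frac12}\psi,\qquad \om(\xi)=(g|\xi|+\sigma|\xi|^3)^{\frac12}.
\]
Near the rest state the conserved energy is comparable to $\|w\|_{L^2}^2$.

Shatah and Zeng \cite{SZ} constructed the stable and unstable manifolds of spectrally unstable traveling waves with surface tension. These manifolds describe the orbits associated with the spectrum off the imaginary axis. They give no information in the center directions, and at the rest state every direction is a center direction. There the basic questions are the following.
\begin{itemize}
\item Do small solutions stay small in the Sobolev norms in which \eqref{E:WW} is well-posed?
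\item If energy moves to high frequencies, can it go on doing so forever while the solution stays regular?
\end{itemize}
The second is the water wave version of Bourgain's problem \cite{Bo} on global orbits with unbounded Sobolev norms.

For small and spatially localized data, global regularity in three dimensions is known for gravity waves \cite{GMS12,Wu}, for capillary waves \cite{GMS15}, and, by the theorem of Deng, Ionescu, Pausader and Pusateri \cite{DIPP}, for \eqref{E:WW}. For periodic data there are extended lifespans \cite{IP,FMM}. Growth of Sobolev norms was first understood for semilinear models. Large finite growth was obtained for the cubic Schr\"odinger equation on $\mathbb T^2$ \cite{CKSTT,GK}, and unbounded orbits on $\R\times\mathbb T^d$ \cite{HPTV} and for the Szeg\H o equation \cite{GG}. For quasilinear models see \cite{MM,CGIS}, and for small scales in the vorticity below a free surface see \cite{Tu}.

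The work closest to ours is that of Langella, Maspero, Murgante and Terracina \cite{LMMT}. They obtain arbitrarily large growth on a finite time interval for periodic two dimensional gravity waves with suitable nonzero constant vorticity. They leave open whether their solutions persist afterwards, and whether a cascade can continue indefinitely. To our knowledge, no global solution of an irrotational water wave system was known to have an unbounded Sobolev norm.

\begin{theorem}\label{T:main}
Let $g,\sigma>0$. For every sufficiently large $s\in\frac32\mathbb N$ there exists $c>0$ such that, for any $\varepsilon>0$, system \eqref{E:WW} has a solution $w\in C^0([0,\infty),H^s(\R^2))$ with the following properties.
\begin{enumerate}
\item $\|w(0)\|_{H^s}\le\varepsilon$ and $\sup_{t\ge0}\|w(t)\|_{H^{s-1}}\le\varepsilon$.
\item For all sufficiently large $t$,
\[
\|h(t)\|_{H^{s+1}}\ge t^c,\qquad \||D|^{\frac12}\psi(t)\|_{H^s}\ge t^c,\qquad \|w(t)\|_{H^s}\le t^{1/s}.
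\]
\item $\|w(t)\|_{W^{4,\infty}}\lesssim\jt^{-3/5}$, and there is $w_\infty\in H^{s-1}\setminus H^s$ such that $w(t)-e^{-it\om(D)}w_\infty\to0$ in $H^{s-1}$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

Thus the spectrally stable rest state is the limit in $H^s$ of initial values of global orbits which escape to infinity in $H^s$. The norm tends to infinity at all late times, and not only along a sequence. Our data are far from localized, so \cite{DIPP} does not apply to them, and global existence is part of what has to be proved. The exponent $c$ is small, the data are only claimed to lie in $H^s$, and we make no assertion about general small data.

In deep water a long gravity wave can have any large phase velocity. So a ripple of wave number $k\gg1$ is resonant with a long wave of wave number $p\approx1/k$, and absorbing it raises $k$ to $k+p$. Resonances of this kind are classical in the physics literature \cite{Be,WM}. The three-wave system is reviewed in \cite{KRB} and was justified for water waves in \cite{SW}. We arrange about $K^2$ long wave packets so that they lift a ripple from frequency $K^{1-\kappa}$ to $K$. The packets are needle shaped and their total energy is small. The state $w_\infty$ consists of infinitely many such blocks.

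As in the Lyapunov--Perron construction of a stable manifold, we solve the equation from $t=+\infty$; we use the compactness form of this idea \cite{Me,Ma}. The growth is then built into $w_\infty$, and the problem is to reach $t=0$ with small data in $H^s$. The main obstacle is that $\int\|w\|_{L^\infty}dt$ diverges like a power of $t$, while quadratic resonances occur at all high frequencies. In low norms we overcome it by the conservation of wave action. In $H^s$ we use a weight which, near each resonance, is a function of the frequency $\om(\xi)-c\xi_1$ seen from the long wave.

Several tools are borrowed. The energy built from the Hessian of the Hamiltonian and from time derivatives follows \cite{SZ}. Normal forms go back to \cite{Sh}, and the weighted energy is in the spirit of the I-method \cite{CKSTT02}. The gain of a derivative on the resonant set, \eqref{E:depletion} below, is a form of the depletion found in \cite{DIPP}.

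Section \ref{S:pre} contains the multilinear and energy estimates. The final state is built in Section \ref{S:blocks}. Low norms are estimated in Section \ref{S:low} and the $H^s$ norm in Section \ref{S:high}. The proof is completed in Section \ref{S:proof}.

\vspace{0.08in}\noindent{\bf Notations.} By scaling we take $g=\sigma=1$. We write $\la f_1,f_2\ra=\mathrm{Re}\int f_1\bar f_2$, $\|\cdot\|_q=\|\cdot\|_{L^q}$, $L=-i\om(D)$, $f^+=f$ and $f^-=\bar f$. We fix $s=3j/2$, and put $\CW=W^{4,r}$ with a large $r<\infty$ chosen in Section \ref{S:blocks}. The action norm is $\|f\|_\CA=\|\om^{-1/2}f\|_2$.

\section{Preliminary analysis}\label{S:pre}

With $H(w)=\int\frac12\psi\CG(h)\psi+\frac12h^2+\sqrt{1+|\nabla h|^2}-1$, system \eqref{E:WW} reads
\be\label{E:eq}
w_t=L\nabla H(w)=L(w+\CN(w)),\qquad \CN(w)=\tfrac12B(w,w)+\CN_3(w).
\ee
Here $B$ is symmetric and bilinear over $\R$, and $\CN_3$ is at least cubic. We use the local theory of \cite[\S4.3]{SZ}; see also \cite{ABZ,La}. For large $s\in\frac32\mathbb N$, data in $H^s$ have a unique solution in $C^0H^s\cap C^1H^{s-3/2}$, forward and backward, for a time depending only on their norm. Higher regularity persists as long as this solution exists.

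\subsection{Multilinear estimates}

\begin{lemma}\label{L:multi}
For $\|w\|_\CW$ small, $H(w)=\frac12\|w\|_2^2+\sum_{d\ge3}H_d(w,\dots,w)$ with symmetric translation invariant forms $H_d$. If $1<q_1,\dots,q_k<\infty$ and $\sum1/q_l=1$, then
\[
|H_d(f_1,\dots,f_d)|\le C^d\prod_{l\le k}\|f_l\|_{q_l}\prod_{l>k}\|f_l\|_{W^{1,r}}.
\]
\end{lemma}

\begin{proof}
Flatten the domain by $x_3\mapsto x_3-h(x)$. The Dirichlet integral becomes $\la(I+\mathbf A)\nabla\phi,\nabla\phi\ra$ on $\{x_3<0\}$, with
\[
\mathbf A=\begin{pmatrix}0&-\nabla h\\-\nabla h^T&|\nabla h|^2\end{pmatrix}.
\]
Let $\mathbf F=\nabla e^{x_3|D|}\psi$. Let $\mathbf P$ be the orthogonal projection onto gradients of functions vanishing at $x_3=0$, so that $\mathbf P\mathbf F=0$. Minimizing gives
\be\label{E:series}
\la\CG(h)\psi,\psi\ra=\|\mathrm{Im}\,w\|_2^2+\sum_{l\ge0}\la\mathbf A(-\mathbf P\mathbf A)^l\mathbf F,\mathbf F\ra.
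\ee
By reflection, $\mathbf P$ has the symbol $\zeta\otimes\zeta/|\zeta|^2$, $\zeta=(\xi,\xi_3)$. The Hilbert space valued Mikhlin theorem shows that $\mathbf P$, $w\mapsto\mathbf F$ and $w\mapsto\nabla h$ are bounded on $L^q_x$ and $W^{1,q}_x$ for $1<q<\infty$, with values in $L^2_{x_3}$ where appropriate. Also $W^{1,r}$ is an algebra contained in $L^\infty$.

In a multilinear term of \eqref{E:series}, single out the leftmost of $f_1,\dots,f_k$. The part of the chain on its left is bounded in $W^{1,r}_xL^2_{x_3}$, after taking adjoints. The part on its right is bounded by H\"older's inequality in the dual Lebesgue space. The terms from the surface area are plain products.
\end{proof}

The cubic term is $\frac12\int h(|\nabla\psi|^2-(|D|\psi)^2)$. Hence $b(f_1,f_2,f_3)=\la B(f_1,f_2),f_3\ra$ is the sum over $\iota\in\{\pm\}^3$ of the forms $\int b_\iota\prod\hat f_l(\xi_l)^{\iota_l}$ on $\{\sum\iota_l\xi_l=0\}$, with
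\be\label{E:b}
b_\iota=\frac18\sum_{\rm cyclic}\frac{\xi_2\cdot\xi_3+\iota_2\iota_3|\xi_2||\xi_3|}{\la\xi_1\ra(|\xi_2||\xi_3|)^{1/2}}.
\ee
In symbols of this kind the subscripts label the three arguments. Put $\Omega_l=\iota_l\om(\xi_l)$ and $\Phi=\sum\Omega_l$. Along the linear flow, the derivative of a form with symbol $q$ has symbol $-i\Phi q$. Using this to integrate by parts in time is what we call a normal form.

Let $Q$ be a rectangle with sides $\varrho=(\varrho_1,\varrho_2)$. Regard a symbol as a function of $p=\xi_1$ and of $\xi$, one of the other two frequencies. We write $q=O_Q(A)$ if $|\p_p^\alpha q|\lesssim A\varrho^{-\alpha}$ for $p\in2Q$ and $|\alpha|\le3$.

\begin{lemma}\label{L:box}
If $\hat V$ is supported in $Q$ and $q=O_Q(A)$, then the form with symbol $q$ is bounded by $CA\|V\|_\infty\|f_2\|_2\|f_3\|_2$. If moreover these bounds hold for $|\xi|^{|\beta|}\p_\xi^\beta q$, $|\beta|\le2$, then the bilinear operator with output frequency $\xi$ satisfies H\"older's inequality in $L^q$, $1<q<\infty$, with constant $CA$.
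\end{lemma}

\begin{proof}
Cut off to $2Q$ and expand in a Fourier series in $p$. Each term is a product with a translate of $V$, combined with a multiplier in $\xi$. The norms of these multipliers have sum $\lesssim A$.
\end{proof}

Bounded multipliers on the two $L^2$ arguments are harmless here, including sharp cutoffs. So symbols may be examined region by region.

\begin{lemma}\label{L:tame}
For $s'>0$ and $\|w\|_\CW$ small,
\[
\|B(f_1,f_2)\|_{H^{s'+\frac12}}\lesssim\|f_1\|_\CW\|f_2\|_{H^{s'}}+\|f_2\|_\CW\|f_1\|_{H^{s'}},\qquad
\|\CN_3(w)\|_{H^{s'}}\lesssim\|w\|_\CW^2\|w\|_{H^{s'}}.
\]
\end{lemma}

\begin{proof}
Decompose dyadically and put the input of highest frequency in $L^2$. Lemma \ref{L:multi} gives the second bound. It also gives the first, except when an input of frequency $\lambda$ meets one of frequency $\lambda'\gg\lambda$.

If the low input occupies a $\psi$ slot of the cubic term, the other two slots contribute $\lambda'^{-1}\lambda'^{1/2}$. If it occupies the $h$ slot, the numerator in \eqref{E:b} equals $\pm\frac12(|\xi_1|^2-(|\xi_2|-|\xi_3|)^2)$, and Lemma \ref{L:box} gains a factor $\lambda/\lambda'$. In both cases we gain half a derivative.
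\end{proof}

\subsection{Energy and dispersive estimates}

Let $V_l(w)$ be the expression for $\p_t^lw$ given by \eqref{E:eq}. Let $E(w)=\frac12D^2H(w)[V_j,V_j]$, and let $E_3$ be its symmetrized cubic part.

\begin{lemma}\label{L:energy}
For smooth solutions with $\|w\|_\CW$ small,
\[
E=\tfrac12\|\om^jw\|_2^2+O(\|w\|_\CW\|w\|_{H^s}^2),\qquad
\frac{dE}{dt}=\mathcal D(w,w,w)+O(\|w\|_\CW^2\|w\|_{H^s}^2),
\]
where $\mathcal D(w,w,w)=\frac12b(w,w,i\om^{2j+1}w)+3E_3(Lw,w,w)$. Both $E_3(f,f,f)$ and $\mathcal D(f,f,f)$ are $O(\|f\|_\CW\|f\|_{H^s}^2)$. The symbol of $E_3$ is $b_\iota$ times a homogeneous polynomial of degree $2j$ in $\Omega$. The symbol of $\mathcal D$ is $b_\iota$ times a homogeneous polynomial of degree $2j+1$ which is divisible by $\Omega_1\Omega_2\Omega_3$.
\end{lemma}

\begin{proof}
We have $\p_tV_j=L(D^2H\,V_j+R_j)$. Here $R_j$ is a sum of terms $D^{k+1}H(w)[V_{l_1},\dots,V_{l_k},\cdot]$ with $k\ge2$, $l_1,\dots,l_k\ge1$ and $l_1+\dots+l_k=j$. Since $L$ is skew,
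\be\label{E:dE}
\frac{dE}{dt}=\tfrac12D^3H(w)[V_1,V_j,V_j]+\la D^2H(w)V_j,LR_j\ra.
\ee
In the cubic part of \eqref{E:dE} each argument carries at least one factor $L$. This gives the divisibility. The other algebraic claims follow by collecting cubic terms.

Call a translation invariant form $A$-bounded if it is bounded by $A$ whenever any two arguments are measured in $L^2\times L^2$ or $L^r\times L^{r'}$, and the others in $W^{1,r}$. By the Leibniz rule, such a form defines an operator from products of $W^{1,r}$ to $W^{1,r}$. Hence substituting one such form into another multiplies the constants. The form $H_d$ is $C^d$-bounded, and $\om(D)$ costs $\lambda^{3/2}$ at frequencies $\lesssim\lambda$. Every term of $E$ or of \eqref{E:dE} arises from a bounded number of substitutions.

Evaluate a term of degree $d$ on dyadic pieces with frequencies $\lambda_1\ge\lambda_2\ge\dots$. Up to a factor $C^d$, $V_l$ costs $\lambda^{3l/2}$, where $\lambda$ is its largest input frequency. Since every $l_k\le j-1$, $LR_j$ costs $\lambda^s\lambda'^{3/2}$, where $\lambda\ge\lambda'$ are its two largest input frequencies. So the terms of $E$ are $C^d\lambda_1^s\lambda_2^s$-bounded, and those of \eqref{E:dE} are $C^d\lambda_1^s\lambda_2^s\lambda_3^{3/2}$-bounded. Put the two highest frequencies in $L^2$ and sum, using $\lambda_1\lesssim d\lambda_2$.
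\end{proof}

The radial function $\om$ has $\om'>0$, and $\om''$ has a single, simple zero near $0.39$. We use the resulting stationary phase bounds \cite{GPW,DIPP}. On a dyadic annulus $|\xi|\approx\lambda$ away from that circle, the kernel of $e^{tL}$ is $O((\lambda+\lambda^{-1})^C/t)$. On $|\xi|\lesssim\lambda$, $\lambda\ge1$, it is $O(\lambda^2\jt^{-5/6})$. By the $TT^*$ argument, on any interval $J$,
\be\label{E:Str}
\|f\|_{L^2(J,\CW)}\lesssim|J|^{\frac1{12}+\frac1r}\Big(\inf_J\|f\|_{H^6}+\|f_t-Lf\|_{L^1(J,H^6)}\Big).
\ee

\section{The final state}\label{S:blocks}

We choose the parameters in the following order. Let $\nu=10^{-5}$. In every bound $K^C$ below, the exponent $C$ is an absolute constant. Take $\mu$ so large that $K^C\le a^{-\nu/2}$ for $a=K^{-\mu}$ and each of the finitely many such $C$. Next take $s$ large in terms of $\mu$, and put
\[
\kappa=s^{-3},\qquad D=s^{10},\qquad r=D/\nu^2.
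\]
Implicit constants may depend on all of these. Finally take $\delta$ small, then $K_1$ large, and set
\[
K_{n+1}=K_n^D,\qquad a_n=K_n^{-\mu},\qquad\Lambda_n=K_n^\kappa,\qquad\tau_{n-1}=a_n^{-9/10},\qquad\vartheta_n=(\cos2^{-n},\sin2^{-n}).
\]
While describing the $n$-th block we drop the index $n$. We use coordinates centered at $a^{-2}\vartheta_n$, with the $x_1$ axis along $\vartheta_n$.

\subsection{A chain of resonant triads}

For $k,p>0$, the resonance $\om(k+p)=\om(k)+\om(p)$ is equivalent to
\[
9kp(k+p)^2=4(1+k^2)(1+p^2).
\]
For large $k$ it has a root $p(k)=\frac4{9k}(1+O(k^{-2}))$. Let
\[
k_0=K/\Lambda,\qquad p_m=p(k_{m-1}),\qquad k_m=k_{m-1}+p_m,
\]
and stop at the first $N$ with $k_N\ge K$. Then $N\lesssim K^2$. Put $v_m=\om'(k_m)$, $u_m=\om'(p_m)$ and $c_m=\om(p_m)/p_m$.

Since $c_m$ is the mean of $\om'$ on $[k_{m-1},k_m]$, we have $v_{m-1}<c_m<v_m$ and $c_{m+1}-v_m\gtrsim K^{-3/2}$. For small $p$, the derivative of $\om'(p)$ with respect to $\om(p)/p$ is $\frac12+o(1)$. Hence, for some $\eta\approx K^{-3/2}$,
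\be\label{E:gaps}
c_{m+1}-c_m\ge4\eta,\qquad u_{m+1}-u_m\ge\eta,\qquad u_m=(\tfrac12+o(1))v_m.
\ee
By convexity, for $k\in[k_0/2,2K]$,
\be\label{E:detune}
|\om(k+p_m)-\om(k)-\om(p_m)|\gtrsim K^{-3/2}|k-k_{m-1}|.
\ee
On the collinear triad $(p_m,k_{m-1},k_m)$, \eqref{E:b} gives $2b_{++-}=\gamma_m$, where $\gamma_m=(p_mk_{m-1})^{1/2}/(2\la k_m\ra)$.

\subsection{Long waves and ripples}

Fix a real Schwartz function $\varphi$ on $\R$ with $\mathrm{supp}\,\hat\varphi\subset[-1,1]$, $\varphi(0)=1$ and $\int\varphi>0$. Fix also $0\ne f\in C_0^\infty((-2,-1))$. Let
\[
T=K^{30}/a,\quad t_1=K^2T,\quad W=a^{-\frac12-2\nu},\quad W'=a^{-\frac12-\nu},
\]
\[
\beta_m=\big((v_m-u_m)(v_{m-1}-u_m)\big)^{\frac12},\qquad\rho_m=\frac{v_m-u_m}{v_{m-1}-u_m}.
\]
By \eqref{E:gaps}, $1\le\rho_1\cdots\rho_m\lesssim(v_N/v_0)^3\le\Lambda^2$. Define $\alpha_m=O(K^Ca)$ and $f_m$ by
\[
\big(\om(k_{m-1})\om(k_m)\big)^{\frac12}\gamma_m\alpha_m=\frac{\pi a\beta_m}{2\int\varphi},\qquad f_0(x_1)=f(x_1/T),\qquad f_m(x_1)=-i\rho_m^{-\frac12}f_{m-1}(x_1/\rho_m).
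\]
Let $\Pi$ be a smooth Fourier cutoff in $x_1$ to frequencies $\lesssim a^{1-\nu}$. The block consists of the free waves
\[
P_m=e^{tL}\big[\alpha_m\varphi(ax_1)\varphi(x_2/W)e^{ip_mx_1}\big],\qquad
S=A\,e^{tL}\big[\om(k_N)^{\frac12}(\Pi f_N)(x_1)\varphi(x_2/W')e^{ik_Nx_1}\big],
\]
for $1\le m\le N$. The constant $A>0$ is fixed by $\|S\|_2=\Lambda K^{-s}$, so that $\|S\|_{H^s}\approx\Lambda$. We call these waves packets, and write $P=\sum P_m$. Each packet has Fourier support in a rectangle $Q$ of diameter $\lesssim a^{1/2}$. For $P_m$ its sides are $2a$ and $2/W$.

The next lemma says that $S$ is the outcome of a ripple of frequency $k_0$ overtaking $P_1,\dots,P_N$ in turn.

\begin{lemma}\label{L:ripple}
There are functions $\Psi,\Psi_1$ on $0\le t\le t_1$, with Fourier support in $\{\frac34k_0\le|\xi|\le\frac32K\}$, such that the following hold with $\mathfrak a=\|S\|_\CA$.
\begin{enumerate}
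\item $\|\Psi(t)\|_\CA=\mathfrak a(1+O(K^{-5}))$, $\|\Psi_1(t)\|_\CA\lesssim K^Ca\,\mathfrak a$, and $\|\Psi(t_1)-S(t_1)\|_\CA\lesssim K^{-5}\mathfrak a$.
\item $\|1_{|\xi|\ge2k_0}\Psi(t)\|_\CA\lesssim K^{-5}\mathfrak a$ for $t\le T/K$.
\item $\mathcal E=(\p_t-L)(\Psi+\Psi_1)+\om B(P,i\Psi)$ satisfies $\int_0^{t_1}\|\mathcal E\|_\CA\,dt\lesssim K^{-5}\mathfrak a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_m=x_1-u_mt$ and $\theta_m=\frac\pi2\int_{-\infty}^{ay_m}\varphi\big/\int\varphi$, with $\theta_0=\frac\pi2$ and $\theta_{N+1}=0$. Put
\[
Y_m=f_m(x_1-v_mt)\sin\theta_m\cos\theta_{m+1},\qquad J_m=\beta_m\p_1\theta_m,\qquad J_0=J_{N+1}=0.
\]
We claim that
\be\label{E:model}
(\p_t+v_m\p_1)Y_m+i(J_mY_{m-1}+J_{m+1}Y_{m+1})=r_m,\qquad\sum_m\int_0^{t_1}\|r_m\|_2\,dt\lesssim K^{-8}\|f_0\|_2.
\ee
Indeed, with $f_l$ evaluated at $x_1-v_lt$,
\begin{align*}
r_m={}&\p_1\theta_m\cos\theta_m\big[(v_m-u_m)f_m\cos\theta_{m+1}+i\beta_mf_{m-1}\sin\theta_{m-1}\big]\\
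&-\p_1\theta_{m+1}\sin\theta_{m+1}\big[(v_m-u_{m+1})f_m\sin\theta_m-i\beta_{m+1}f_{m+1}\cos\theta_{m+2}\big].
\end{align*}
Consider the first line; the second is treated in the same way. Outside the strip $|y_m|\le K/a$ we have $\p_1\theta_m=O(aK^{-\infty})$. Inside the strip the bracket vanishes unless $t\ge T/K$. For such $t$, \eqref{E:gaps} gives $a|y_{m\pm1}|\ge K$, so $\cos\theta_{m+1}$ and $\sin\theta_{m-1}$ equal $1+O(K^{-\infty})$. By the definition of $f_m$, the expression $(v_m-u_m)f_m+i\beta_mf_{m-1}$ vanishes on $y_m=0$. Hence the bracket is $O(K^2/(aT))$ in the strip.

The first line thus contributes at most $K^2T^{-1}(K/a)^{1/2}t_1\approx K^{-10.5}T^{1/2}$. Summing over $m$ proves \eqref{E:model}.

The coupling in \eqref{E:model} is skew, so $\sum\|Y_m\|_2^2$ is constant up to a relative error $O(K^{-8})$. By the support of $f_m$, up to errors $O(K^{-\infty})$, only $Y_0$ is present for $t\le T/K$, and only $Y_N=f_N(x_1-v_Nt)$ at $t=t_1$. Define
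\[
\Psi=A\sum_{m=0}^N\om(k_m)^{\frac12}(\Pi Y_m)\,\varphi(x_2/W')\,e^{i(k_mx_1-\om(k_m)t)}.
\]
Each derivative of $Y_m$ or $J_m$ in $x_1$ costs $O(a)$, so $\Pi$ only causes errors $O(a^\infty)$. In computing $(\p_t-L)\Psi+\om B(P,i\Psi)$ we make the following replacements.
\begin{itemize}
\item Replace $L$, on the envelopes of $\Psi$ and of $P_m$, by transport at the group velocity. On $[0,t_1]$ the relative error is $K^Ct_1(a^{2-2\nu}+W'^{-2})\lesssim K^Ca^{2\nu}$.
\item Replace $\varphi(x_2/W)$ by $1$. The relative error is $O(W'/W)=O(a^\nu)$.
\item Replace the symbol of $\om B$ by its value at the central frequencies. The relative error is $O(K^Ca^{1/2})$.
\end{itemize}
Since $\|\hat P\|_1t_1\lesssim K^C$, these replacements contribute $O(K^Ca^\nu\mathfrak a)$ to the integral in (3).

What remains of $\om B(P,i\Psi)$ is a sum of terms $Z(t,x)e^{i(k'x_1-\om't)}$, where
\[
(k',\om')=\pm(k_l,\om(k_l))\pm(p_m,\om(p_m)).
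\]
By the choice of $\alpha_m$, the resonant terms $k_{m-1}+p_m$ and $k_m-p_m$ combine with $(\p_t-L)\Psi$ into the left side of \eqref{E:model}. In all other terms $|\om(k')-\om'|\ge K^{-C}$, by \eqref{E:detune} or because $\om'<0$. Let $\Psi_1$ be the sum of $iZe^{i(k'x_1-\om't)}/(\om(k')-\om')$ over these terms. Since $\|Z\|_2\lesssim K^Ca\mathfrak a$ and $Z$ is slowly varying, $(\p_t-L)\Psi_1$ cancels them up to $O(K^Ca^{2-\nu}\mathfrak a)$. This proves (3). The statements (1) and (2) follow from the properties of the $Y_m$ and the first replacement.
\end{proof}

\subsection{Nonresonance, decay and separation}

\begin{lemma}\label{L:nonres}
Let $Q$ be the rectangle of $P_m$ and $\xi_1=p\in2Q$. Put $R=\min\{|\xi_2|,|\xi_3|\}$.
\begin{enumerate}
\item If $R\le k_0/2+1$, then $b_\iota/\Phi=O_Q(K^C)$.
\item If $R\ge1$ and $\iota_2=\iota_3$, then $b_\iota/\Phi=O_Q(K^CR^{-2})$.
\item If $R\ge2$ and $\iota=(+,+,-)$, then
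\be\label{E:depletion}
b_\iota=\Phi b_1+b_0,\qquad b_0,\,b_1=O_Q(K^C/R).
\ee
\end{enumerate}
\end{lemma}

\begin{proof}
For $R\ge1$, \eqref{E:b} gives $b_\iota=O_Q(K^CR^{-1/2})$. If $\iota_2=\iota_3$ then $|\Phi|\approx R^{3/2}$, which gives (2). If $\iota_2=-\iota_3$ and $1\le R\le k_0/2+1$, then $|\Omega_2+\Omega_3|\le\frac34v_0|p|$. Since $\om(p)\ge(1-o(1))v_0|p|$, we get $|\Phi|\ge\om(p)/5$.

Now let $R\le2$, and let $x\le y\le z\le x+y$ be the lengths of the three frequencies. Then $x\le|p|$ is small. As $\om(t)-t^{1/2}$ is Lipschitz on $[0,4]$,
\[
\om(z)-\om(y)\le(\sqrt2-1)x^{1/2}+Cx\le\tfrac12\om(x).
\]
Hence $|\Phi|\ge\frac12\om(x)$. This is at least $K^{-C}$ unless one frequency, say $\xi_2=\xi$, has $|\xi|\le p_m/4$. In that case use $\xi$ as the second variable. By \eqref{E:b}, $b_\iota=O_Q(K^C|\xi|^{1/2})$. Moreover, either $|\Phi|\ge K^{-C}$ or $\Phi=\pm\om(\xi)+O_Q(K^C|\xi|)$. This proves (1).

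For (3) we have $\xi_3=\xi_2+p$. Expanding \eqref{E:b} and $\Phi$ gives
\[
b_\iota=\frac{p\cdot\xi_2}{4|p|^{1/2}|\xi_2|^{3/2}}+O_Q(K^CR^{-1}),\qquad\Phi=-\frac{3\,p\cdot\xi_2}{2|\xi_2|^{1/2}}+O_Q(K^C).
\]
So we may take $b_1=-1/(6|p|^{1/2}|\xi_2|)$.
\end{proof}

We next record the size of the packets:
\be\label{E:size}
\begin{gathered}
\|P_m\|_2\lesssim a^{\frac14-2\nu},\qquad\|P_m(t)\|_\infty\lesssim a^{-3\nu}\min\{a,\ a^{\frac12}t^{-\frac12},\ a^{-\frac12}t^{-1}\},\\
\|S\|_2+\jt\|S(t)\|_\infty\lesssim a^{100}.
\end{gathered}
\ee
The three bounds in the minimum come from $\|\hat P_m\|_1$, from van der Corput's lemma in the transverse frequency, and from the $L^1$--$L^\infty$ estimate. The last of these also gives the bound on $S$, as $s$ is large.

Interpolate these bounds and compare with powers of $t$. The worst time is $t=a^{-2}$, where $\|P_m\|_\infty$ is about $t^{-3/4}$ and $\|P_m\|_6$ is about $t^{-13/24}$. Summing over the packets $V$ of all blocks, with $n$ the block of $V$, we obtain
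\be\label{E:decay}
\sum_VK_n^C\|V(t)\|_q\le\delta\jt^{-\beta(q)},\qquad\beta(2)=0,\quad\beta(6)=0.5415,\quad\beta(r)=\beta(\infty)=0.74.
\ee

\begin{lemma}\label{L:sep}
The bound $\|B(V,V')\|_{H^{10}}\lesssim a^{100}\jt^{-10}\|V\|_2\|V'\|_2$ holds in the following cases, and also with $iV$ in place of $V$.
\begin{enumerate}
\item $V$ is a packet of block $n$ and $V'$ is a packet of an earlier block, for $t\ge0$.
\item $V=\Psi$ and $V'$ is a packet of an earlier block, for $0\le t\le t_1$.
\item $V=S$ and $V'=P_m$, for $t\ge t_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the output frequency and integrate by parts in the frequency of $V$, in the direction $\vartheta_n$. The derivative of the phase is the difference of the positions of the two waves.

In (1) this difference is $\gtrsim a^{-2}+t$, since block $n$ is ahead and faster, while a derivative of the amplitude costs at most $KT$. In (2) these two quantities are $a^{-2}$ and $Kt_1$. In (3) they are $t$ and $KT$. So each step gains at least a power of $K$, and also a power of $t$ when $t$ is large. Repeating it proves the bound.
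\end{proof}

\subsection{An approximate solution}

Fix $n_*\in\mathbb N$. Let $\chi_n(t)=\chi(a_n^2t)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put
\[
\CU=\sum_{n\le n_*}(P^n+\chi_nS^n),\qquad w_*=\CU+\CU_2.
\]
Here $\CU_2$ is the normal form correction, with symbol a constant times $\om b_\iota/\Phi$, which removes the terms $\frac12LB(P^n,P^n)$ and $\frac12\chi_n^2LB(S^n,S^n)$.

For $P^n$ the divisors were estimated in Lemma \ref{L:nonres}. For $S^n$, either the output frequency is near $\pm2k_N$ and $|\Phi|\ge1$, or it is $\xi=O(a^{1/2})$ and $\Phi=\pm\om(\xi)+O(K^{1/2}|\xi|)$. In each case the symbol satisfies the Mikhlin condition of Lemma \ref{L:box} with constant $K^C$. So \eqref{E:size} and \eqref{E:decay} give
\be\label{E:U2}
\|\CU_2\|_{W^{20,r}}\lesssim\delta^2\jt^{-1.48},\qquad\|\CU_2\|_{W^{20,3}}\lesssim\delta^2\jt^{-1.083},\qquad\|\CU_2\|_{H^s}\lesssim\delta^2\jt^{-0.74}.
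\ee

The residual $\CR_*=\p_tw_*-L(w_*+\CN(w_*))$ contains three kinds of terms. Those with $\chi_n'$ and those covered by Lemma \ref{L:sep} are $O(a_n^{50}\jt^{-10})$. The rest are $LB(\CU,\CU_2)$, $\frac12LB(\CU_2,\CU_2)$ and $L\CN_3(w_*)$. By Lemma \ref{L:multi}, with three factors of $\CU$ measured in $L^6$,
\be\label{E:res}
\|\CR_*(t)\|_{H^6}\lesssim\delta^3\jt^{-1.624}.
\ee
All these bounds are uniform in $n_*$.

\section{Estimates in low norms}\label{S:low}

From now on $w$ is the smooth solution with $w(\tau_{n_*})=w_*(\tau_{n_*})$, considered on an interval $[t_0,\tau_{n_*}]$ with $t_0\ge0$. Put $z=w-w_*$ and $J_t=[t,2t+1]\cap[t_0,\tau_{n_*}]$.

\begin{proposition}\label{P:low}
Assume $\|w(t)\|_{H^s}\le\jt$ on $[t_0,\tau_{n_*}]$. Then on this interval
\be\label{E:low}
\|z(t)\|_{H^{10}}\le\delta\jt^{-0.6},\qquad\|z\|_{L^2(J_t,\CW)}\le\delta\jt^{-0.52}.
\ee
\end{proposition}

\begin{proof}
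We argue by continuity from $\tau_{n_*}$. Assume the second bound in \eqref{E:low}, together with
\be\label{E:boot}
\|z(t)\|_{H^{-3/4}}\le\delta^2\jt^{-0.62}.
\ee
Since $\|z\|_{H^s}\lesssim\jt$ and $s$ is large, interpolation gives $\|z\|_{H^{10}}\lesssim\delta^{1.9}\jt^{-0.615}$. This implies the first bound in \eqref{E:low}. The equation for $z$ is $z_t=Lz+LB(\CU,z)+\CR$, where
\[
\CR=L\big(\tfrac12B(z,z)+B(\CU_2,z)+\CN_3(w)-\CN_3(w_*)\big)-\CR_*.
\]
Apply Lemma \ref{L:multi}, placing the factor $z$ of highest frequency in $L^2$. With \eqref{E:decay}, \eqref{E:U2} and \eqref{E:res}, this yields
\[
\|\CR\|_{H^6}\lesssim(\|z\|_\CW+\delta^2\jt^{-1.48})\|z\|_{H^{10}}+\delta^3\jt^{-1.624}.
\]
Hence $\|\CR\|_{L^1(J_t,H^6)}\lesssim\delta^{2.9}\jt^{-0.624}$.

{\it Step 1. The action.} Let $M_0=\min\{\om,1\}$. Then $\la M_0\om^{-1}z,z\ra\approx\|z\|_{H^{-3/4}}^2$, and
\[
\frac12\frac d{dt}\la M_0\om^{-1}z,z\ra=b(\CU,z,iM_0z)+\la M_0\om^{-1}z,\CR\ra.
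\]
The symmetrized symbol of the first term is $\frac i2b_\iota\,(\iota_2M_0(\xi_2)+\iota_3M_0(\xi_3))$. It vanishes if $\iota_2=-\iota_3$ and $|\xi_2|,|\xi_3|\ge1$. This cancellation removes every resonance with the long waves.

For a packet $P^n_m$, the remaining regions are covered by Lemma \ref{L:nonres}(1) and (2). They are removed by a normal form of size $K_n^C\|P_m^n\|_\infty\|z\|_{H^{-3/4}}^2$. For $\chi_nS^n$, the region where $\iota_2=\iota_3$ and $|\xi_2|\ge4K_n$ has $|\Phi|\approx|\xi_2|^{3/2}$, and is removed in the same way. In the other regions for $S^n$ all frequencies are $\lesssim K_n$. There we bound the form directly by $K_n^C\|S^n\|_\infty\|z\|_{H^{-3/4}}^2$, and $\sum_nK_n^C\|S^n\|_\infty\le\delta/\jt$.

The sum of the normal forms is $O(\delta\|z\|_{H^{-3/4}}^2)$. Their time derivatives produce new terms in which one factor $z$ is replaced by $LB(\CU,z)+\CR$. Writing $Z=\|z\|_{H^{-3/4}}$, we conclude that
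\[
Z(t)^2\lesssim\int_t^{\tau_{n_*}}\Big(\delta\la t'\ra^{-1}Z^2+Z\big(\|\CR\|_{H^6}+\delta^2\la t'\ra^{-1.48}\|z\|_{H^{10}}\big)\Big)dt'\lesssim\delta^{4.9}\jt^{-1.24}.
\]
This improves \eqref{E:boot}.

{\it Step 2. The Strichartz norm.} We apply \eqref{E:Str} on $J_t$. The terms $LB(\chi_nS^n,z)$ are controlled by \eqref{E:size}. In $B(P^n,z)$, split $z$ at the frequency $k_0/2$ of block $n$.

Consider the high part. For $t\ge a_n^{-1000}$ we have $\|P^n\|_{W^{20,r}}\le a_n\jt^{-0.996}$. For $t\le a_n^{-1000}$, the high part of $z$ has $H^{10}$ norm $\lesssim k_0^{10-s}\jt\le a_n\jt^{-1}$, because $s$ is large in terms of $\mu$. Altogether these terms are $O(\delta^{1.9}\jt^{-0.61})$ in $L^1(J_t,H^6)$.

The low part is removed by a normal form, using Lemma \ref{L:nonres}(1). Summed over $n$, the correction to $z$ is $O(\delta\jt^{-0.74}\|z\|_2)$ in $H^6$. The new forcing terms are
\[
O\big(\delta\jt^{-0.74}\|LB(\CU,z)+\CR\|_2\big),
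\]
which are also $O(\delta^{1.9}\jt^{-0.61})$ in $L^1(J_t,H^6)$. So \eqref{E:Str} gives
\[
\|z\|_{L^2(J_t,\CW)}\lesssim\delta^{1.9}\jt^{-0.61+\frac1{12}+\frac1r}\le\delta^{1.9}\jt^{-0.52},
\]
which closes the argument.
\end{proof}

\section{Estimates at the top regularity}\label{S:high}

Fix $n\le n_*$ and use the notation and coordinates of block $n$. Let $I=[\max\{t_0,\tau_{n-1}\},\tau_n]$ and $K'=K^{1/s}$. Throughout this section we assume \eqref{E:low} and
\be\label{E:hyp}
\|w(t)\|_{H^s}\le\Lambda^2\quad\text{on }I.
\ee
By the choice of $D$ and $\kappa$, any absolute power of $a_{n-1}^{-1}$ is at most $\Lambda$, and $\Lambda^{20s}\le K'^{1/4}$. Write
\[
w=U+y,\qquad U=P^n+\sum_{n'<n}(P^{n'}+S^{n'}).
\]
Then $U$ is a free wave with frequencies $\le\Lambda$. The remainder $y$ consists of $z$, $\CU_2$, $\chi_nS^n$, and the long waves of later blocks. On $I$ we have $t\ge a^{-0.9}$ and $t^{2/r}\le a^{-\nu}$. So \eqref{E:size}, \eqref{E:U2} and \eqref{E:low} give
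\be\label{E:ints}
\int_I\|y\|_\CW\,dt\lesssim a^{0.01},\qquad\int_I\|w\|_\CW^2\,dt\lesssim a^{0.85},\qquad\sup_I\|w\|_\CW\lesssim a^{1/2}.
\ee
The last two bounds also hold for $\|V\|_\infty$, for each packet $V$ of $U$. Moreover,
\be\label{E:ints2}
\int_I\|P_m\|_\infty\,dt\lesssim a^{-\frac12-4\nu},\qquad\sum_{V\text{ in earlier blocks}}\int_I\|V\|_\infty\,dt\lesssim\Lambda^2.
\ee

\subsection{An almost conserved norm}

Choose a smooth nondecreasing $F$ with $|F^{(l)}(\tau)|\lesssim\Lambda^{10s}\tau^{2j+1-l}$, such that
\begin{itemize}
\item $F(\tau)=0$ for $\tau\le\om(K')$, and $F(\tau)\ge\tau^{2j+1}$ for $\tau\ge\om(2K')$;
\item $F$ equals the constant $F_*=(2\om(\Lambda^3K))^{2j+1}$ on $[\om(k_0/4),\om(\Lambda^3K)]$;
\item $F(\tau)=\tau^{2j+1}$ for $\tau\ge4\om(\Lambda^3K)$.
\end{itemize}
The flat part handles the chain, where only the action is conserved. At higher frequencies the wave $P_m$ is still resonant with waves traveling almost perpendicularly to it. These lie in the strips
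\[
\Sigma_m=\{\xi:\ |\p_1\om(\xi)-c_m|<\eta,\ |\xi|\ge\tfrac12\Lambda^3K\},
\]
which are disjoint by \eqref{E:gaps}.

Write $\xi^{(1)}$ for the component of $\xi$ along the $x_1$ axis. On $\Sigma_m$ we have $|\xi^{(1)}|\lesssim(K|\xi|)^{1/2}$. Let $\Gamma(\xi)=c_m\xi^{(1)}$ on $\Sigma_m$, and $\Gamma=0$ outside the strips. Then $|\Gamma|\lesssim K|\xi|^{1/2}\lesssim\Lambda^{-3}\om$ on the strips. Let $\zeta$ be a smooth cutoff with $\zeta=1$ on $[0,\om(a^{-0.7})]$ and $\zeta=0$ beyond $2\om(a^{-0.7})$. Define
\[
\mathfrak F(\tau,\tau')=(1-\zeta(\tau))F(\tau)+\zeta(\tau)F(\tau'),\qquad M=\mathfrak F(\om,\om-\Gamma),\qquad\|f\|_M^2=\la M\om^{-1}f,f\ra.
\]
We note four properties of $M$.
\begin{itemize}
\item $0\le M\lesssim\Lambda^{10s}\om^{2j+1}$.
\item $M\gtrsim\om^{2j+1}$ for $|\xi|\ge2K'$.
\item $M=F_*$ for $k_0/3\le|\xi|\le\frac45\Lambda^3K$.
\item $\tilde M=M-\om^{2j+1}$ is supported in $|\xi|\le2a^{-0.7}$, and $|\tilde M|\lesssim K^C\la\xi\ra^{2s+\frac12}$.
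\end{itemize}

\begin{proposition}\label{P:weight}
For $t\in I$, $\big|\|w(t)\|_M^2-\|w(\tau_n)\|_M^2\big|\lesssim K'^{-1/4}$.
\end{proposition}

\begin{proof}
Let $\mathcal H=E(w)+\frac12\la\tilde M\om^{-1}w,w\ra$. By Lemma \ref{L:energy} and \eqref{E:ints}, $\mathcal H=\frac12\|w\|_M^2+O(a^{1/2}\Lambda^4)$. By Lemmas \ref{L:tame} and \ref{L:energy},
\[
\frac{d\mathcal H}{dt}=\CT(w,w,w)+O(K^Ca^{-0.35}\|w\|_\CW^2),
\]
where $\CT$ is the symmetrization of $\mathcal D(w,w,w)+\frac12b(w,w,i\tilde Mw)$. The error integrates to $O(K^Ca^{0.5})$. The same two lemmas give $|\CT(f,f,f)|\lesssim K^C\|f\|_\CW\|f\|_{H^s}^2$. The symbol of $\CT$ is $\frac i6b_\iota\fs$, with
\be\label{E:symbol}
\fs=\sum_l\iota_lM(\xi_l)+\Phi\,\mathcal P(\Omega).
\ee
Here $\mathcal P$ is a homogeneous polynomial of degree $2j$, and $\fs-\sum\iota_l\tilde M(\xi_l)$ is a polynomial divisible by $\Omega_1$.

{\it Step 1. Reduction to one packet and two high frequencies.} Let $\flat$ denote a smooth cutoff to $|\xi|\le K'$ which equals $1$ on $|\xi|\le K'/2$. Since $M=0$ there,
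\[
\CT(w_\flat,w_\flat,w_\flat)=3E_3(Lw_\flat,w_\flat,w_\flat)=\frac d{dt}E_3(w_\flat,w_\flat,w_\flat)+O(K^C\|w\|_\CW^2),
\]
where we used $K'^s=K$. Next,
\[
\CT(w,w,w)-\CT(w_\flat,w_\flat,w_\flat)=\CT(y,y,y)-\CT(y_\flat,y_\flat,y_\flat)+3\CT(U,y+y_\flat,y-y_\flat).
\]
The first two terms on the right integrate to $O(K^Ca^{0.01})$. In the last term both high frequencies exceed $K'/4$, and there $y=w$.

It remains to estimate $\int\CT(V,\Pi_2w,\Pi_3w)\,dt$. Here $V$ is a packet of $U$, with rectangle $Q$, and $\Pi_2,\Pi_3$ are bounded multipliers supported in $|\xi|\ge K'/4$.

{\it Step 2. A sufficient decomposition.} Write $p=\xi_1$, $\xi=\xi_2$ and $R=|\xi|$. Suppose that, region by region and up to bounded multipliers on the last two arguments,
\be\label{E:decomp}
b_\iota\fs=\Phi q+q',\qquad q'=O_Q(\epsilon_VR^{2s}),\qquad
q=\begin{cases}O_Q(K^CR^{2s-\frac12}),&R\le a^{-1.1},\\O_Q(K^CR^{2s-\frac32}),&R>a^{-1.1}.\end{cases}
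\ee
Here $\epsilon_V=K^Ca^{0.55}$ if $V=P_m$, and $\epsilon_V=\Lambda^{11s}K'^{-1/2}$ if $V$ belongs to an earlier block.

By Lemma \ref{L:box} and \eqref{E:ints2}, the terms $q'$ contribute $O(K^Ca^{0.04}+K'^{-1/4})$ in total. The terms $\Phi q$ are removed by a normal form, with boundary terms $O(K^Ca^{1/2})$. The new terms have $L\CN(w)$ in place of one factor $w$. By Lemma \ref{L:tame}, the quadratic part of $\CN$ then loses half a derivative and $\CN_3$ loses one, in both cases only for $R\le a^{-1.1}$. So these terms are bounded by
\[
K^C\int_I\|V\|_\infty\big(a^{-0.55}\|w\|_\CW+a^{-1.1}\|w\|_\CW^2\big)dt\lesssim K^Ca^{0.25}.
\]
Hence the proposition follows from \eqref{E:decomp}.

{\it Step 3. Generalities on the symbol.} We have $b_\iota=O_Q(K^CR^{-1/2})$, and $K^C$ can be replaced by $\Lambda$ for earlier blocks. Treating $\tilde M(\xi_3)$ as a multiplier on the third argument, we also have $\fs=O_Q(K^CR^{2s+1/2})$.

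If $\iota_2=\iota_3$, then $|\Phi|\approx R^{3/2}$ and we take $q=b_\iota\fs/\Phi$. By symmetry and conjugation we may now assume $\iota=(+,+,-)$, so that $\xi_3=\xi+p$.

If $R>a^{-1.1}$, then $\tilde M$ vanishes at $\xi$ and $\xi+p$. So $\fs=O_Q(K^CR^{2s})$, with $\Lambda$ in place of $K^C$ for earlier blocks, and we take $q'=b_\iota\fs$. From now on $R\le a^{-1.1}$.

Suppose that near both $\xi$ and $\xi+p$ we have $M=\mathfrak F(\om,\om-c\xi^{(1)})$ with the same constant $c$. Use $\om(\xi+p)=\om(\xi)+\om(p)-\Phi$ and $M(p)=0$ in \eqref{E:symbol}. This gives $\fs=\fs_0+\Phi\fs_1$, where $\fs_1=O_Q(K^CR^{2s})$ and
\be\label{E:s0}
\fs_0=\mathfrak F(\tau,\tau')-\mathfrak F\big(\tau+\om(p),\ \tau'+\om(p)-cp^{(1)}\big),\qquad\tau=\om(\xi),\quad\tau'=\om(\xi)-c\xi^{(1)}.
\ee
The term $b_\iota\fs_1$ is admissible as a part of $q$. So in such regions only $b_\iota\fs_0$ needs attention.

{\it Step 4. Packets of earlier blocks.} Let $V$ belong to block $n'<n$. Its frequencies make an angle $\approx2^{-n'}$ with the $x_1$ axis.

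If $|\xi^{(1)}|\le R/\Lambda$, it follows that $|\Phi|\ge R^{1/2}/\Lambda$. We take $q=b_\iota\fs/\Phi$. Otherwise neither $\xi$ nor $\xi+p$ lies in a strip. Then \eqref{E:s0} applies with $c=0$, and gives $\fs_0=O_Q(\Lambda^{10s+1}R^{2s})$. Since $R\ge K'/4$, we may take $q'=b_\iota\fs_0$.

{\it Step 5. The packets $P_m$.} There are five regions.

(a) $R\le k_0/2$. Take $q=b_\iota\fs/\Phi$, by Lemma \ref{L:nonres}(1). Powers of $R$ are absorbed in $K^C$.

(b) $k_0/2\le R\le\frac34\Lambda^3K$. Here $M(\xi)=M(\xi+p)=F_*$, so $\fs=\Phi\mathcal P$.

In the remaining regions $R\ge\frac34\Lambda^3K$. This implies
\be\label{E:step}
|p|\,|\nabla^2\om(\xi)|\lesssim\Lambda K^{-1}R^{-1/2}\lesssim\Lambda^{-1/2}\eta.
\ee
We also use
\be\label{E:phase}
\om(p)-c_mp^{(1)}=O_Q(K^Ca).
\ee
This holds because the left side vanishes at the center of $Q$, is even in the transverse variable, and $W^{-2}\le a$.

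(c) $R\le a^{-0.8}$ and $|\p_1\om(\xi)-c_m|>\eta/2$. By \eqref{E:step} and \eqref{E:phase},
\[
\Phi=p_m\big(c_m-\p_1\om(\xi)\big)+O_Q\big(\Lambda^{-1/2}p_m\eta+K^Ca^{1/2}R^{1/2}\big).
\]
Hence $|\Phi|\gtrsim p_m\eta$ and $1/\Phi=O_Q(K^C)$. By \eqref{E:depletion}, $b_\iota/\Phi=O_Q(K^C/R)$. Take $q=b_\iota\fs/\Phi$.

(d) $R\le\frac12a^{-0.7}$ and $|\p_1\om(\xi)-c_m|\le\eta/2$. By \eqref{E:step}, both $\xi$ and $\xi+p$ lie in $\Sigma_m$. So \eqref{E:s0} applies with $c=c_m$ and $\zeta=1$. By \eqref{E:phase},
\[
\fs_0=F(\tau')-F\big(\tau'+\om(p)-c_mp^{(1)}\big)=O_Q(K^CaR^{2s}).
\]
Take $q'=b_\iota\fs_0$.

(e) In what is left, $R\ge\frac12a^{-0.7}$. Formula \eqref{E:s0} applies, with $c=c_m$ if $R\le a^{-0.8}$ and with $c=0$ otherwise. It gives $\fs_0=O_Q(K^CR^{2s})$. By \eqref{E:depletion}, $b_\iota\fs_0=\Phi b_1\fs_0+b_0\fs_0$. The first term is admissible for $q$, and the second is $O_Q(K^Ca^{0.7}R^{2s})$.

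This proves \eqref{E:decomp}.
\end{proof}

\subsection{Following the ripple}

Let $\Theta(t)=\Psi(t)$ for $t<t_1$, and $\Theta(t)=S(t)$ for $t\ge t_1$.

\begin{proposition}\label{P:follow}
For $t\in I$, $\ \|(w-\Theta)(t)\|_M^2\le\|(w-S)(\tau_n)\|_M^2+CK'^{-1/4}$.
\end{proposition}

\begin{proof}
Since $M=F_*$ on the Fourier support of $\Theta$,
\[
\|w-\Theta\|_M^2=\|w\|_M^2-2F_*\la\om^{-1}w,\Theta\ra+F_*\|\Theta\|_\CA^2.
\]
Both $\|w\|_M^2$ and $F_*\mathfrak a^2$ are $O(\Lambda^{11s})$. The first term is controlled by Proposition \ref{P:weight}, and the last by Lemma \ref{L:ripple}(1). That lemma also bounds the jump of the middle term at $t_1$ by $O(\Lambda^{11s}K^{-5})$.

For $t<t_1$, equation \eqref{E:eq} gives
\[
\frac d{dt}\la\om^{-1}w,\Psi+\Psi_1\ra=\la\om^{-1}w,\mathcal E\ra+\la\CN(w)-B(P,w),i\Psi\ra+\la\CN(w),i\Psi_1\ra.
\]
Multiply by $F_*$ and integrate. The function $\mathcal E$ has Fourier support where $M=F_*$. So the first term contributes $O(\Lambda^{11s}K^{-5})$, by Lemma \ref{L:ripple}(3). By Lemma \ref{L:tame} and \eqref{E:ints}, the last term contributes
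\[
O\Big(K^Ca\int_{I\cap[0,t_1]}\|w\|_\CW\,dt\Big)=O(a^{1/2}).
\]
The boundary terms containing $\Psi_1$ are $O(K^Ca)$.

At the frequencies of $\Psi$ we have
\[
\CN(w)-B(P,w)=B(U-P,y)+\tfrac12B(y,y)+\CN_3(w).
\]
The first of these is negligible by Lemma \ref{L:sep}(2), since $\la B(U-P,y),i\Psi\ra=\la y,B(U-P,i\Psi)\ra$. The other two contribute $K^C\int_I(\|y\|_\CW+\|w\|_\CW^2)\,dt\lesssim K^Ca^{0.01}$.

For $t\ge t_1$ we have $\frac d{dt}\la\om^{-1}w,S\ra=\la\CN(w),iS\ra$. This is estimated in the same way, now using Lemma \ref{L:sep}(1) and (3) for the whole of $B(U,iS)$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

{\it Step 1. Uniform bounds.} We show that $w$ exists on $[0,\tau_{n_*}]$ and that, uniformly in $n_*$,
\be\label{E:final}
\|w(t)\|_{H^s}\lesssim\Lambda_n\ \text{ on }[\tau_{n-1},\tau_n],\qquad\|w(t)\|_{H^s}\lesssim\delta\ \text{ on }[0,\tau_0].
\ee
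We argue by continuity, backward in time. Assume \eqref{E:hyp} on each $[\tau_{n-1},\tau_n]$, and $\|w\|_{H^s}\le1$ on $[0,\tau_0]$. Since $\Lambda_n^2\le\tau_{n-1}$, Proposition \ref{P:low} applies. Put
\[
Z_n=\big\|1_{|\xi|\ge2K'_{n+1}}w(\tau_n)\big\|_{H^s}.
\]
Then $Z_{n_*}=0$. We prove by downward induction that $Z_n\le\Lambda_{n+1}^{-1/2}$.

Suppose this holds for $n$. At time $\tau_n$ the later ripples are not yet switched on in $w_*$. So $w-S^n=z+\CU_2$ on the support of $M$. On $|\xi|\le2K'_{n+1}$, the $M$-norm of this function is $\lesssim\Lambda_n^{5s}K_{n+1}\tau_n^{-0.6}\le K_{n+1}^{-1}$. At higher frequencies $M=\om^{2j+1}$. So Proposition \ref{P:follow} gives, for $t\in[\tau_{n-1},\tau_n]$,
\be\label{E:high}
\big\|1_{|\xi|\ge2K_n'}(w-\Theta)(t)\big\|_{H^s}\lesssim Z_n+K_n'^{-1/8}\lesssim\Lambda_n^{-1}.
\ee
For the lower frequencies, \eqref{E:low} gives, with $\Lambda_0=\delta$,
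\be\label{E:lowpart}
\big\|1_{|\xi|\le2K_n'}w(t)\big\|_{H^s}\lesssim\Lambda_{n-1}+K_n\tau_{n-1}^{-0.6}\lesssim\Lambda_{n-1}.
\ee
By Lemma \ref{L:ripple}(1), $\|\Theta\|_{H^s}\lesssim\Lambda_n$. This proves the first bound in \eqref{E:final} and improves \eqref{E:hyp}.

At the time $\tau_{n-1}\le T/K_n$ the ripple still has frequency $k_0=K_n/\Lambda_n$. By Lemma \ref{L:ripple}(2),
\[
\|\Theta(\tau_{n-1})\|_{H^s}\lesssim\Lambda_n^{1-s}+\Lambda_nK_n^{-5}\le\Lambda_n^{-1}.
\]
Together with \eqref{E:high}, this yields $Z_{n-1}\le\Lambda_n^{-1/2}$. With \eqref{E:lowpart} it also yields $\|w(\tau_{n-1})\|_{H^s}\lesssim\Lambda_{n-1}$. So the argument continues into the preceding interval.

In particular $\|w(\tau_0)\|_{H^s}\lesssim\delta$. By \eqref{E:size}, \eqref{E:U2} and \eqref{E:low}, $\int_0^{\tau_0}\|w\|_\CW\,dt\lesssim\delta$. Lemma \ref{L:energy}, the conservation of $H$ and Gronwall's inequality then give the second bound in \eqref{E:final}. The local theory allows us to continue $w$ down to $t=0$.

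{\it Step 2. The limit $n_*\to\infty$.} By \eqref{E:final} and the equation, a subsequence of these solutions converges weakly in $H^s$, for every $t\ge0$. Then $h$, $\nabla h$, $\nabla^2h$ and $\nabla\psi$ converge locally uniformly.

In particular the multiplication operators $\mathbf A$ converge strongly on $L^2$. The polarized form of \eqref{E:series} then shows that $\CG(h)\psi$ converges weakly to the corresponding expression for the limit. Being bounded in $H^{s-1/2}$, it also converges locally uniformly. So the limit $w$ solves \eqref{E:WW} on $[0,\infty)$. By uniqueness in $H^{s-3/2}$ and local existence in $H^s$, it is continuous in $H^s$.

It satisfies \eqref{E:final}. It also satisfies $\|w-w_*\|_{H^{10}}\le\delta\jt^{-0.6}$, where $w_*$ now contains all the blocks.

{\it Step 3. Conclusion.} By \eqref{E:final}, $\|w(0)\|_{H^s}\lesssim\delta$ and $\|w(t)\|_{H^s}\lesssim\jt^\kappa$. The latter bound also holds for $w_*$. Interpolating with the $H^{10}$ bound gives
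\[
\|w-w_*\|_{H^{s-1}}\lesssim\delta^{1/s}\jt^{-1/(2s)}.
\]
Let $w_\infty=\sum_n(P^n+S^n)(0)$. Since $\|S^n\|_{H^s}\approx\Lambda_n$ and $\|S^n\|_{H^{s-1}}\approx\Lambda_n/K_n$, we have $\|w_\infty\|_{H^{s-1}}\lesssim\delta$ and $w_\infty\notin H^s$. By \eqref{E:U2}, $w_*-e^{tL}w_\infty$ is $O(\delta)$ in $H^{s-1}$ and tends to $0$ there. Together with \eqref{E:decay}, this proves (1) and (3) for $\delta$ small, and the upper bound in (2).

Finally let $t\in[\tau_n,\tau_{n+1}]$, and let $Q$ be the rectangle of $S^n$. On the frequencies $Q\cup(-Q)$,
\[
w(t)=S^n(t)+O_{L^2}(\tau_n^{-0.6}),
\]
and $\tau_n^{-0.6}$ is much smaller than $\|S^n\|_2=\Lambda_nK_n^{-s}$. As $Q$ and $-Q$ are disjoint, the real and the imaginary part of $w(t)$ both have $H^s$ norm $\gtrsim\Lambda_n$. Since $\tau_{n+1}\le K_n^{\mu D^2}$, the lower bounds in (2) hold with $c=\kappa/(2\mu D^2)$. \qed

\begin{remark}
Both restoring forces and the infinite depth are used in Section \ref{S:blocks}. They make the phase velocity of long waves and the group velocity of short waves unbounded together. The two horizontal dimensions are used in the decay estimates \eqref{E:decay} and \eqref{E:Str}. The proof does not cover finite depth, a one dimensional surface, or periodic waves.
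\end{remark}

\begin{thebibliography}{99}

\bibitem{ABZ} T.~Alazard, N.~Burq, and C.~Zuily. On the water-wave equations with surface tension. {\em Duke Math. J.}, 158:413--499, 2011.

\bibitem{Be} D.~J. Benney. A general theory for interactions between short and long waves. {\em Stud. Appl. Math.}, 56:81--94, 1977.

\bibitem{Bo} J.~Bourgain. Problems in Hamiltonian PDE's. {\em Geom. Funct. Anal.}, Special Volume, Part I:32--56, 2000.

\bibitem{CGIS} Y.~Cacchi\`o, F.~Giuliani, F.~Iandoli, and R.~Scandone. Long time strong Sobolev instability for quasilinear NLS. arXiv:2609.37593, 2026.

\bibitem{CKSTT02} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation. {\em Math. Res. Lett.}, 9:659--682, 2002.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. {\em Invent. Math.}, 181:39--113, 2010.

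\bibitem{DIPP} Y.~Deng, A.~D. Ionescu, B.~Pausader, and F.~Pusateri. Global solutions of the gravity-capillary water-wave system in three dimensions. {\em Acta Math.}, 219:213--402, 2017.

\bibitem{FMM} R.~Feola, R.~Montalto, and F.~Murgante. Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves. arXiv:2604.20968, 2026.

\bibitem{GG} P.~G\'erard and S.~Grellier. The cubic Szeg\H o equation and Hankel operators. {\em Ast\'erisque}, 389, 2017.

\bibitem{GMS12} P.~Germain, N.~Masmoudi, and J.~Shatah. Global solutions for the gravity water waves equation in dimension 3. {\em Ann. of Math.}, 175:691--754, 2012.

\bibitem{GMS15} P.~Germain, N.~Masmoudi, and J.~Shatah. Global existence for capillary water waves. {\em Comm. Pure Appl. Math.}, 68:625--687, 2015.

\bibitem{GK} M.~Guardia and V.~Kaloshin. Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation. {\em J. Eur. Math. Soc.}, 17:71--149, 2015.

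\bibitem{GPW} Z.~Guo, L.~Peng, and B.~Wang. Decay estimates for a class of wave equations. {\em J. Funct. Anal.}, 254:1642--1660, 2008.

\bibitem{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov, and N.~Visciglia. Modified scattering for the cubic Schr\"odinger equation on product spaces and applications. {\em Forum Math. Pi}, 3:e4, 2015.

\bibitem{IP} A.~D. Ionescu and F.~Pusateri. Long-time existence for multi-dimensional periodic water waves. {\em Geom. Funct. Anal.}, 29:811--870, 2019.

\bibitem{KRB} D.~J. Kaup, A.~Reiman, and A.~Bers. Space-time evolution of nonlinear three-wave interactions.~I. {\em Rev. Modern Phys.}, 51:275--309, 1979.

\bibitem{LMMT} B.~Langella, A.~Maspero, F.~Murgante, and S.~Terracina. Transfer of energy for pure-gravity water waves with constant vorticity. arXiv:2604.08343, 2026.

\bibitem{La} D.~Lannes. {\em The water waves problem}. Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

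\bibitem{Ma} Y.~Martel. Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations. {\em Amer. J. Math.}, 127:1103--1140, 2005.

\bibitem{MM} A.~Maspero and F.~Murgante. One dimensional energy cascades in a fractional quasilinear NLS. Preprint, 2024.

\bibitem{Me} F.~Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. {\em Comm. Math. Phys.}, 129:223--240, 1990.

\bibitem{SW} G.~Schneider and C.~E. Wayne. Estimates for the three-wave interaction of surface water waves. {\em European J. Appl. Math.}, 14:547--570, 2003.

\bibitem{Sh} J.~Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. {\em Comm. Pure Appl. Math.}, 38:685--696, 1985.

\bibitem{SZ} J.~Shatah and C.~Zeng. Invariant manifolds for capillary waves and a class of quasilinear PDEs. arXiv:2602.17844, 2026.

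\bibitem{Tu} Y.~Tu. Small scale creation in 2D gravity-capillary water waves with vorticity. arXiv:2604.19380, 2026.

\bibitem{WM} K.~M. Watson and J.~B. McBride. Excitation of capillary waves by longer waves. {\em J. Fluid Mech.}, 250:103--119, 1993.

\bibitem{Wu} S.~Wu. Global wellposedness of the 3-D full water wave problem. {\em Invent. Math.}, 184:125--220, 2011.

\end{thebibliography}

\end{document}
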